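# Bipartite hypotraceable graphs and hypohamiltonian graphs of arbitrarily large connectivity and girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jooken recently constructed the first bipartite hypotraceable graphs. They all have minimum degree 3 and girth 4. We prove that, for all $k$ and $g$, there are $k$-connected bipartite hypotraceable graphs of girth at least $g$ of every sufficiently large even order. Without the girth condition, the connectivity can be linear in the order. We prove the same statements for hypohamiltonian graphs, which are never bipartite. In particular, 4-connected hypohamiltonian graphs exist, which answers a 1978 question of Thomassen.

## 1. Introduction

A graph $G$ is *hypotraceable* if it has no Hamiltonian path but $G-z$ has one for every vertex $z$. It is *hypohamiltonian* if the same holds with cycles in place of paths.

### Previous results

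Answering a 1978 question of Grötschel, Jooken [4] proved that bipartite hypotraceable graphs exist for every even order $n\ge200$. He showed that they can have $(1/4+o(1))n^2$ edges, that there are $2^{(1/4+o(1))n^2}$ of them, and that every bipartite graph is an induced subgraph of one. All his examples contain 4-cycles and vertices of degree 3.

Even without bipartiteness, the largest connectivity previously attained was, to my knowledge, 3. For 3-connected hypotraceable graphs, which go back to Horton, see [8]. Three related problems have remained open.

* Thomassen [9] asked whether a hypohamiltonian graph can be 4-connected, or even have minimum degree at least 4 (see also [3]).
* The largest known girth of a hypohamiltonian graph was 7, attained for example by Coxeter's graph (see [2, 3]). I know of no hypotraceable graph of larger girth either.
* It was not known whether the longest paths of a 4-connected graph must have a common vertex (see [1, 10]).

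### New results

**Theorem 1.** *Fix integers $k\ge4$ and $g\ge3$. For every sufficiently large even $n$, statements (a)–(c) hold.*

*(a) There is a $k$-connected bipartite hypotraceable graph of order $n$ and girth at least $g$, with maximum degree bounded in terms of $k$ and $g$.*

*(b) There is an $\lfloor n/298\rfloor$-connected bipartite hypotraceable graph of order $n$.*

*(c) There are $2^{n^2/4-O(n\log n)}$ nonisomorphic $k$-connected bipartite hypotraceable graphs of order $n$, and some have $n^2/4-O(n)$ edges.*

*Moreover:*

*(d) Every bipartite graph of girth at least $g$ is an induced subgraph of a $k$-connected bipartite hypotraceable graph of girth at least $g$.*

**Theorem 2.** *Fix integers $k\ge4$ and $g\ge3$. For every sufficiently large $n$, there is a $k$-connected hypohamiltonian graph of order $n$ and girth at least $g$. There is also an $\lfloor n/394\rfloor$-connected hypohamiltonian graph of order $n$.*

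Theorem 2 answers Thomassen's questions and shows that the girth is unbounded. In a hypotraceable graph every vertex is missed by a longest path. Theorem 1 therefore shows that no fixed connectivity forces the longest paths to share a vertex, even in bipartite graphs of large girth. We do not address the questions in [4] on planarity and smallest order.

### Method

We replace each node of a fixed digraph by a large bipartite block. A Hamiltonian path then induces a flow with one unit source and one unit sink. Deleting a vertex instead creates a source or sink of *two* units. We design digraphs in which two extra units allow the flow to connect all nodes, while one unit does not.

The use of a freely chosen balanced bipartite piece is suggested by the graph $S$ in [4], but our obstruction to traceability is different. The proofs are self-contained and use no computation.

## 2. Flexible blocks

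A *block* is a bipartite graph $H$ with sides $A,B$ and a set $\Pi$ of distinguished vertices, called *ports*. Let $Z\subseteq V(H)$ with $|Z|\le1$. A nonempty set $T\subseteq\Pi\setminus Z$ is *$Z$-balanced* if

$$|T\cap A|-|T\cap B|=2\bigl(|A\setminus Z|-|B\setminus Z|\bigr).\tag{1}$$

Such a set has even size. The block is *flexible* if, for every such $Z$, every $Z$-balanced $T$ and every partition of $T$ into pairs, the pairs can be joined by disjoint paths that together cover exactly $V(H)\setminus Z$.

**Lemma 3.** *Given $k\ge4$, $g\ge3$ and $M\ge k$, there are $r_0$ and $\Delta$ with the following property. Let $A,B$ be disjoint sets whose sizes are at least $r_0$ and differ by at most one. Let $\Pi$ contain $M$ vertices of each. Then there is a flexible $k$-connected block with sides $A,B$, ports $\Pi$, maximum degree at most $\Delta$ and girth at least $g$, in which distinct ports are at distance at least $g$.*

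We prove this in Section 6. A reader interested only in connectivity can think of the blocks as large complete bipartite graphs.

**Lemma 4.** *Suppose that vertex-disjoint flexible blocks span a graph $G$, and let $z\in V(G)$. Let $E$ be a matching in $G-z$ whose edges join ports and are not edges of the blocks. Suppose that:*

*(i) contracting each block turns $E$ into a connected multigraph on the set of all blocks;*

*(ii) in each block $H$, the ends of the edges of $E$ form a $(\{z\}\cap V(H))$-balanced set.*

*Then $G-z$ has a Hamiltonian cycle containing $E$.*

*Proof.* By (ii), all degrees of the contracted multigraph are even, so it has an Euler tour. The passages of this tour through a block pair up the ends of $E$ in that block. Use flexibility to join these pairs by disjoint paths covering all vertices of the block other than $z$. These paths and $E$ form the required cycle. ∎

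## 3. Networks and gates

A *network* is a finite digraph without loops or parallel arcs, in which each arc is *wide* or *narrow*. A narrow arc has a positive integer capacity. A *flow* $f$ assigns a nonnegative integer to each arc, not exceeding the capacity on a narrow arc. We do not require conservation, and we define the *excess*

$$\partial f(v)=\text{outflow at }v-\text{inflow at }v.$$

A flow is *connected* if its positive arcs, with directions ignored, form a connected graph on all nodes. We write $\mathbf 1_v$ for the indicator function of a node $v$. We identify an arc or a directed path with the unit flow along it.

### From a network to a graph

Fix $k\ge4$, $g\ge3$ and a network whose wide arcs connect all its nodes when directions are ignored. Construct a graph $G$ as follows.

* For each node $v$, take a block from Lemma 3 with sides $A_v,B_v$, where $|A_v|=|B_v|\ge r_0$. Different blocks may have different sizes.
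* For each arc $uv$, add edges, called *links*, between ports of $A_u$ and ports of $B_v$. A wide arc gets $k$ links. A narrow arc gets as many links as its capacity.

Choose $M$, depending only on $k$ and the network, so that the links can form a matching with two unused ports left on each side of each block. We place them in this way.

Let $G^+$ be obtained from $G$ by adding all missing edges between $A_v$ and $B_v$ for every node $v$, and between $A_u$ and $B_v$ for every *wide* arc $uv$.

**Lemma 5.** *The graph $G$ is $k$-connected, has girth at least $g$, and has maximum degree at most $\Delta+1$. If all sides of all blocks have size at least $r$, then $G^+$ is $r$-connected.*

*Proof.* After deleting fewer than $k$ vertices, every block remains connected and every wide arc retains a link. Hence $G$ is $k$-connected. The same argument, with $r$ in place of $k$, applies to $G^+$.

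The links form a matching, which gives the degree bound. It also shows that a cycle using a link contains a path inside a block between two distinct ports. Such a cycle has length at least $g$, as does every cycle inside a block. ∎

For a spanning subgraph $Q$ of $G^+$, let $f_Q(uv)$ be the number of edges of $Q$ between $A_u$ and $B_v$. This is a flow. An edge inside a block contributes equally to the degree sums of its two sides, so

$$\partial f_Q(v)=\sum_{x\in A_v}\deg_Q x-\sum_{x\in B_v}\deg_Q x.\tag{2}$$

### Gates

A *gate* $\Gamma$ *with rows from $u$ to $u'$ and columns from $v$ to $v'$* has 48 new *inner* nodes $p_{ij},y_{ij},q_{ij}$, where $1\le i,j\le4$. Its arcs form:

* four *rows* $u\to p_{i1}\to p_{i2}\to p_{i3}\to p_{i4}\to u'$;
* four *columns* $v\to q_{1j}\to q_{2j}\to q_{3j}\to q_{4j}\to v'$;
* sixteen *triangles* $p_{ij}\to y_{ij}\to q_{ij}\to p_{ij}$.

Each arc $q_{ij}p_{ij}$ is narrow with capacity 1. The other arcs of the gate are wide. Inner nodes meet no further arcs of the network.

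Let $R(\Gamma)$ be the sum of the unit flows along the four rows, and $C(\Gamma)$ the corresponding sum for the columns. For a given flow, let $\alpha(\Gamma)$ be its total on the *first* arcs of the rows, and $\beta(\Gamma)$ its total on the *last* arcs of the columns. Put $[x\in\Gamma]=1$ if $x$ is an inner node of $\Gamma$, and $[x\in\Gamma]=0$ otherwise.

**Lemma 6.** *Let $Q$ be a connected spanning subgraph of $G^+$. Suppose that $f=f_Q$ has excess $\mathbf 1_\sigma-\mathbf 1_\tau$, where possibly $\sigma=\tau$. Then every gate $\Gamma$ satisfies*

$$\alpha(\Gamma)+[\sigma\in\Gamma]\ge4\qquad\text{or}\qquad\beta(\Gamma)+[\tau\in\Gamma]\ge4.$$

*Proof.* Suppose both inequalities fail. Then some row $i$ has zero flow on its first arc and has $\sigma$ in none of its four triangles. At every node of these triangles, outflow is at most inflow.

Since $Q$ is connected, some arc at $y_{ij}$ has positive flow. Hence, for each $j$,

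$$f(p_{ij}y_{ij})\ge1\ge f(q_{ij}p_{ij}).$$

The row arc leaving $p_{ij}$ therefore carries no more flow than the row arc entering $p_{ij}$. So all of row $i$ has zero flow.

Similarly, some column $j$ has zero flow on its last arc and has $\tau$ in none of its triangles. At every node of these triangles, inflow is at most outflow. Thus $f(y_{i'j}q_{i'j})\ge1\ge f(q_{i'j}p_{i'j})$ for each $i'$. The column arc entering $q_{i'j}$ therefore carries no more flow than the one leaving it. So all of column $j$ has zero flow.

Consequently, no edge of $Q$ leaves the union of the blocks of $p_{ij},y_{ij},q_{ij}$. This contradicts the connectedness of $Q$. ∎

We need one more piece of notation. For a directed path $P$, possibly a single node, let $\widehat P$ be the flow $2P$ plus one unit around every gate triangle, **except** a triangle whose two wide arcs both lie on $P$. Then $\partial\widehat P=2\,\partial P$, and $\widehat P$ is positive on both wide arcs of every triangle.

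## 4. Proof of Theorem 1

Take five nodes $h,s_1,s_2,t_1,t_2$. Add three gates $\Gamma_{11},\Gamma_{12},\Gamma_{21}$, where $\Gamma_{ab}$ has rows from $s_a$ to $h$ and columns from $h$ to $t_b$. Add narrow arcs

$$hs_1,\ t_1h\quad\text{of capacity }6,\qquad\qquad hs_2,\ t_2h\quad\text{of capacity }2.$$

This network has $5+3\cdot48=149$ nodes, and its wide arcs connect them all. Form $G$ and $G^+$ as in Section 3. Both are bipartite, with sides $\bigcup A_v$ and $\bigcup B_v$ of equal size.

### The graph $G^+$ has no Hamiltonian path

A Hamiltonian path $Q$ would have one end in some $B_\sigma$ and the other in some $A_\tau$. By (2), $\partial f_Q=\mathbf 1_\sigma-\mathbf 1_\tau$. The node $\sigma$ is either $s_a$, or an inner node of one gate, or neither. Summing over the gates whose rows start at $s_a$ therefore gives

$$\sum_\Gamma\bigl(\alpha(\Gamma)+[\sigma\in\Gamma]\bigr)\le f_Q(hs_a)+1.$$

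The right side is at most 7 for $a=1$ and at most 3 for $a=2$. So at most one gate satisfies the first inequality of Lemma 6. The same argument at $t_1,t_2$ shows that at most one gate satisfies the second. There are three gates, a contradiction.

### Every $G-z$ has a Hamiltonian path

Reversing all arcs gives an isomorphic network. Explicitly, exchange $s_a$ with $t_a$ and $\Gamma_{ab}$ with $\Gamma_{ba}$, and send $p_{ij},y_{ij},q_{ij}$ to $q_{5-j,5-i},y_{5-j,5-i},p_{5-j,5-i}$. Reversal corresponds to exchanging the two sides of every block. We may thus assume that $z\in B_v$ for some node $v$.

Define

$$\begin{aligned}
f_1&=C(\Gamma_{11})+C(\Gamma_{21})+R(\Gamma_{12})+4\,hs_1+6\,t_1h,\\
f_2&=R(\Gamma_{11})+C(\Gamma_{21})+C(\Gamma_{12})+4\,hs_1+4\,t_1h+2\,t_2h.
\end{aligned}$$

Then $\partial f_b=2\cdot\mathbf 1_h-2\cdot\mathbf 1_{t_b}$. Choose $b\in\{1,2\}$ and a directed path $P$ from $v$ to $h$ as follows.

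* If $v=h$, let $P$ be trivial. Choose $b$ so that $z$ lies on no link of $t_bh$. This is possible because the links form a matching.
* If $v=s_a$, let $P$ be a row starting at $s_a$, and put $b=2$.
* If $v=t_c$, let $P=t_ch$, and put $b=3-c$.
* If $v$ is in triangle $(i,j)$ of $\Gamma_{ac}$, start at $v$ and follow $p_{ij}\to y_{ij}\to q_{ij}$ as far as $q_{ij}$. Continue along column $j$ and the arc $t_ch$. Put $b=3-c$.

Start with $f_b+\widehat P$. Add one unit around the cycle formed by $hs_2$ and a row of $\Gamma_{21}$. If $t_2h$ still has zero flow, add one unit around the cycle formed by a column of $\Gamma_{12}$ and $t_2h$. Call the result $f$. Then

$$\partial f=2\cdot\mathbf 1_v-2\cdot\mathbf 1_{t_b},\qquad v\ne t_b.$$

Every gate has positive flow on all its rows or all its columns, and the three nodes of each triangle are joined by positive arcs. The four narrow arcs at $h$ are also positive. Thus $f$ is connected.

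We check that every arc $e$ has at least $f(e)$ links avoiding $z$. Recall that $z$ lies on at most one link, and that the corresponding arc enters $v$.

* Wide arcs carry at most $3<k$ units.
* The arcs $hs_1,hs_2$ carry 4 and 1 units, below their capacities.
* The arc $t_bh$ is full, and none of its links contains $z$.
* The arc $t_{3-b}h$ is full if it lies on $P$, and then $v\ne h$. Otherwise it carries 4 units out of 6, or 1 out of 2.
* An arc $q_{ij}p_{ij}$ carries at most one unit. It carries none if $v=p_{ij}$, by the definition of $\widehat P$.

Choose $f(e)$ links avoiding $z$ for each arc $e$. Add to these a temporary edge between two unused ports of $A_{t_b}$, and call the resulting matching $E$. In the block of a node $u$, the number of ends of $E$ in $A_u$ minus the number in $B_u$ is 2 if $u=v$, and 0 otherwise. This is exactly (1).

Lemma 4 gives a Hamiltonian cycle of $G-z$ plus the temporary edge, passing through that edge. Deleting the temporary edge leaves a Hamiltonian path of $G-z$.

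### Conclusion

Together with Lemma 5, this shows that **every graph between $G$ and $G^+$ is $k$-connected, bipartite and hypotraceable**. The sizes $|A_v|=|B_v|\ge r_0$ are arbitrary, so every large even order $n$ is available.

For (a), take $G$.

For (b), make the 149 blocks as equal in size as possible. All their sides have size at least $\lfloor n/298\rfloor$, so $G^+$ has the required connectivity.

For (c), give every block except that of $h$ sides of size $r_0$. Then $G$ has $O(n)$ edges and $G^+$ has $n^2/4-O(n)$ edges. There are $2^{n^2/4-O(n)}$ labelled graphs between them, and an isomorphism class contains at most $n!$ of these.

For (d), let $J$ be the given bipartite graph and make the block of $h$ sufficiently large. Since $G$ has bounded degree, we can greedily place the two sides of $J$ in $A_h$ and $B_h$ so that all chosen vertices are at pairwise distance at least $g$ in $G$. Add the edges of $J$. This copy of $J$ is induced. A cycle using edges of both $G$ and $J$ contains a path in $G$ between two distinct chosen vertices, so the girth remains at least $g$. ∎

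## 5. Proof of Theorem 2

Let $\delta\in\{0,1\}$ have the same parity as $n$. Take six nodes $w_0,w_1,w_2,w_3,s,t$ and the following four gates.

| Gate | Rows | Columns |
|---|---|---|
| $\Gamma_1$ | from $w_0$ to $w_1$ | from $w_1$ to $t$ |
| $\Gamma_2$ | from $w_2$ to $w_1$ | from $w_1$ to $t$ |
| $\Gamma_3$ | from $s$ to $w_2$ | from $w_2$ to $w_3$ |
| $\Gamma_4$ | from $s$ to $w_2$ | from $w_1$ to $t$ |

Add five narrow arcs.

| Arc | $e_1=w_1w_0$ | $e_2=w_1w_2$ | $e_3=w_3w_2$ | $w_2s$ | $tw_1$ |
|---|---|---|---|---|---|
| Capacity | $c_1=3-\delta$ | $c_2=3+\delta$ | $c_3=3-\delta$ | $6$ | $10$ |

The wide arcs connect all nodes. Construct $G$ and $G^+$ as before, with one change: **the nodes $w_0$ and $w_3$ share a block, with its sides exchanged**. Precisely,

$$A_{w_3}=B_{w_0},\qquad B_{w_3}=A_{w_0},\qquad |A_{w_0}|=|B_{w_0}|+\delta.$$

There are $5+4\cdot48=197$ blocks. The nodes $w_0,w_3$ are nonadjacent and have no common neighbour, so every edge between blocks still belongs to a unique arc. Lemmas 5 and 6 hold with the same proofs. Equation (2) is unchanged except at the shared block, where it becomes

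$$\partial f_Q(w_0)-\partial f_Q(w_3)=\sum_{x\in A_{w_0}}\deg_Qx-\sum_{x\in B_{w_0}}\deg_Qx.\tag{3}$$

### The graph $G^+$ has no Hamiltonian cycle

Suppose $Q$ is a Hamiltonian cycle, and put $f=f_Q$. The excess vanishes outside $\{w_0,w_3\}$ and sums to zero. The right side of (3) is $2\delta$. Hence

$$\partial f=\delta(\mathbf 1_{w_0}-\mathbf 1_{w_3}).$$

Apply Lemma 6 with $\sigma=w_0$, taking $\tau=w_3$ if $\delta=1$ and $\tau=w_0$ if $\delta=0$. Each gate then has $\alpha\ge4$ or $\beta\ge4$.

The excesses at $w_0$ and $w_3$ give

$$\alpha(\Gamma_1)=f(e_1)+\delta\le3,\qquad\beta(\Gamma_3)=f(e_3)+\delta\le3.$$

Let $U$ consist of $w_2,w_3,s$, all inner nodes of $\Gamma_3$, and the nodes $p_{ij}$ of $\Gamma_4$. Its total excess is $-\delta$. Listing the arcs that leave or enter $U$ gives

$$\alpha(\Gamma_2)-f(e_2)+\sum_{i,j}\bigl(f(p_{ij}y_{ij})-f(q_{ij}p_{ij})\bigr)=-\delta,$$

where the sum is over the triangles of $\Gamma_4$. Each summand is nonnegative, as in the proof of Lemma 6. Therefore $\alpha(\Gamma_2)\le c_2-\delta=3$.

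It follows that $\beta(\Gamma_1)$, $\beta(\Gamma_2)$ and $\alpha(\Gamma_3)$ are all at least 4. Conservation at $t$ and $s$ now yields $\beta(\Gamma_4)\le10-8$ and $\alpha(\Gamma_4)\le6-4$. This contradicts Lemma 6.

### Every $G-z$ has a Hamiltonian cycle

Let $z$ lie in the block of $v$, where we regard the shared block as that of $w_0$. Put $\varepsilon=1$ if $z\in B_v$, and $\varepsilon=-1$ if $z\in A_v$. We construct a connected flow $f$ with

$$\partial f=\delta(\mathbf 1_{w_0}-\mathbf 1_{w_3})+\varepsilon(2\cdot\mathbf 1_v-\mathbf 1_{w_0}-\mathbf 1_{w_3}).\tag{4}$$

**Step 1.** Choose a directed path $P$ between $v$ and some $w_l$. If $v\in\{w_0,w_1,w_2\}$, take the trivial path. Otherwise proceed as follows.

* If $\varepsilon=1$, the path starts at $v$. From an inner node, follow the wide arcs of its triangle to $q_{ij}$, then the rest of column $j$, and then $tw_1$ if the column ends at $t$. From $s$ take a row. From $t$ take $tw_1$.
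* If $\varepsilon=-1$, the path ends at $v$. To reach an inner node, follow its row to $p_{ij}$ and then the wide arcs of its triangle to $v$, beginning with $w_2s$ if the row starts at $s$. To reach $s$ take $w_2s$. To reach $t$ take a column.

In all cases $\partial\widehat P=2\varepsilon(\mathbf 1_v-\mathbf 1_{w_l})$.

**Step 2.** Call the rows of $\Gamma_1$, the rows of $\Gamma_2$ and the columns of $\Gamma_3$ *lanes* of types 1, 2 and 3, respectively. A lane of type $i$ has excess $d_i$ and the arc $e_i$ has excess $-d_i$, where

$$d_1=\mathbf 1_{w_0}-\mathbf 1_{w_1},\qquad d_2=\mathbf 1_{w_2}-\mathbf 1_{w_1},\qquad d_3=\mathbf 1_{w_2}-\mathbf 1_{w_3}.$$

We have

$$\delta(\mathbf 1_{w_0}-\mathbf 1_{w_3})=\sum_i(3-c_i)d_i,\qquad
\varepsilon(2\cdot\mathbf 1_{w_l}-\mathbf 1_{w_0}-\mathbf 1_{w_3})=\sum_i x_id_i,\tag{5}$$

where, for $l=0,1,2,3$ respectively,

$$(x_1,x_2,x_3)=\varepsilon(1,-1,1),\quad\varepsilon(-1,-1,1),\quad\varepsilon(-1,1,1),\quad\varepsilon(-1,1,-1).$$

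There is an index $m$ such that $x_m=1$ and $z$ lies on no link of $e_m$. Indeed, some $x_i$ always equals 1. If $z$ lies on a link of $e_1,e_2$ or $e_3$, then $z\in B_{w_0}\cup A_{w_1}\cup B_{w_2}$. In that case $(l,\varepsilon)$ is $(0,1)$, $(1,-1)$ or $(2,1)$, so two of the $x_i$ equal 1. At most one of these two indices is excluded by $z$.

Define $f'$ as follows. Send one unit along each of the four lanes of type $m$, and $c_m$ units along $e_m$. For $i\ne m$, send one unit along each of $x_i+2$ distinct lanes of type $i$, and $c_i-1$ units along $e_i$. Then

$$\partial f'=\sum_i(x_i+3-c_i)d_i.$$

**Step 3.** Define

$$f''=4\,w_2s+8\,tw_1+
\begin{cases}
R(\Gamma_3)+C(\Gamma_4)+C(\Gamma_{3-m}),&m\in\{1,2\},\\
R(\Gamma_4)+C(\Gamma_1)+C(\Gamma_2),&m=3.
\end{cases}$$

This has zero excess. By (5), $f=\widehat P+f'+f''$ satisfies (4). Every gate has positive flow on all its rows or all its columns. The wide arcs of the triangles and the five narrow arcs outside the gates are also positive. Hence $f$ is connected.

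Each arc $e$ again has at least $f(e)$ links avoiding $z$:

* Wide arcs carry at most $3<k$ units.
* Among $e_1,e_2,e_3$, only $e_m$ is full, and its links avoid $z$.
* The arcs $w_2s$ and $tw_1$ respect their capacities, and are full only if they lie on $P$. No link of an arc of $P$ contains $z$, since $P$ starts at $v$ when $z\in B_v$ and ends at $v$ when $z\in A_v$.
* An arc $q_{ij}p_{ij}$ carries at most one unit. If its link contains $z$, then $z\in A_{q_{ij}}\cup B_{p_{ij}}$. Then $P$ contains both wide arcs of that triangle, so $q_{ij}p_{ij}$ carries no flow.

Let $E$ consist of $f(e)$ such links for each arc $e$. At an unshared block, (4) is exactly the balance condition (1). At the shared block, the number of ends of $E$ in $A_{w_0}$ minus the number in $B_{w_0}$ is $\partial f(w_0)-\partial f(w_3)$. This equals $2\delta$ if $v\ne w_0$, and $2\delta+2\varepsilon$ if $v=w_0$, again as (1) requires. By Lemma 4, $G-z$ is Hamiltonian.

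Thus $G$ and $G^+$ are hypohamiltonian. With blocks as equal in size as possible, every side has size at least $\lfloor(n-\delta)/394\rfloor=\lfloor n/394\rfloor$. Lemma 5 completes the proof. ∎

## 6. Proof of Lemma 3

Put $V=A\cup B$. Call a graph on $V$ *sparse* if identifying all ports to one vertex gives a multigraph with no cycle shorter than $g$. Loops and pairs of parallel edges count as cycles. A sparse graph has girth at least $g$, and its ports are at pairwise distance at least $g$.

We build a bounded number of sparse graphs, each providing some of the required paths, and superimpose them. The next lemma keeps the union sparse. Its proof is an exchange argument in the style of Sauer and Spencer [7].

**Lemma 7.** *Let $F,F'$ be sparse graphs on $V$ with maximum degree at most $D$. Partition $V\setminus\Pi$ into classes, each with more than $(2D|\Pi|+1)^g$ vertices. There is a permutation $\pi$ of $V$, fixing every port and preserving every class, such that $F\cup\pi F'$ is sparse.*

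*Proof.* For each permitted $\pi$, colour $F$ red and $\pi F'$ blue. Take their union, keeping parallel edges, and identify the ports. Call this multigraph $U$. Choose $\pi$ to maximise the girth $\lambda$ of $U$ and, subject to that, to minimise the number of $\lambda$-cycles.

Suppose $\lambda<g$, and take a $\lambda$-cycle $K$. It has edges of both colours, so it changes colour at two or more vertices. One of these, say $v$, is not the identified port vertex. The maximum degree of $U$ is at most $2D|\Pi|$. Hence some $w$ in the class of $v$ is at distance greater than $g$ from $v$.

Exchange $v$ and $w$ in the blue edges, obtaining $U'$. We regard $U$ and $U'$ as having the same edges, with some ends moved.

Consider a cycle of $U'$ of length at most $\lambda$. If it avoids $v$ and $w$, it is a cycle of $U$. Otherwise, cut it at its vertices in $\{v,w\}$ into one or two segments. In $U$, each segment has both ends in $\{v,w\}$ and is too short to join $v$ to $w$. It is therefore a cycle of $U$, of length at least $\lambda$. So there is only one segment, and its length is $\lambda$.

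Thus $U'$ has no cycle shorter than $\lambda$, and the edge set of each of its $\lambda$-cycles is a $\lambda$-cycle of $U$. But the edges of $K$ form a $v$–$w$ path in $U'$. This contradicts the choice of $\pi$. ∎

### Templates

Split each of $A\setminus\Pi$ and $B\setminus\Pi$ into $L$ classes of nearly equal size, where the constant $L$ is chosen below. We construct bipartite graphs with sides $A,B$, called *templates*.

A *long path* in a template is a path of length at least $g$ whose interior vertices are non-ports of degree 2 in that template. We initially give each long path length $g$ or $g+1$, according to the sides of its ends. Its interior vertices, and all other auxiliary vertices, are non-ports not otherwise used in that template.

**Type I: $Z$ is empty or is one port.** Make one template for each such $Z$, each $Z$-balanced set $T$, and each pairing of $T$. Join the first pair by a concatenation of long paths passing through all ports outside $T\cup Z$. Join each other pair by one long path.

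The set $W$ covered by these disjoint paths satisfies

$$2\bigl(|W\cap A|-|W\cap B|\bigr)=|T\cap A|-|T\cap B|.$$

By (1), the vertices outside $W\cup Z$ are equally divided between $A$ and $B$. Insert them all into one long path. The paths now cover exactly $V\setminus Z$.

**Type II: $Z$ is one vertex of a class $C=\{z_1,\dots,z_N\}$.** The $Z$-balanced sets do not depend on which vertex of $C$ is chosen. Make one template for each class $C$, each balanced set $T$, and each pairing of $T$.

We use a variant of the ladder-shaped absorbers of [5, 6]. Fix an odd $\ell\in\{g,g+1\}$. A *switch* on two vertices $z,z'$ of the same side consists of a cycle

$$z\,a_1a_2\cdots a_\ell\,z'\,b_\ell\cdots b_2b_1\,z$$

and a long path from $b_i$ to $a_{i+1}$ for each $1\le i<\ell$. Writing $\sim$ for these long paths, the switch contains the two $a_1$–$b_\ell$ paths

$$a_1\,z\,b_1\sim a_2a_3\sim b_2b_3\sim\cdots\sim a_{\ell-1}a_\ell\sim b_{\ell-1}b_\ell,$$

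$$a_1a_2\sim b_1b_2\sim a_3a_4\sim\cdots\sim b_{\ell-2}b_{\ell-1}\sim a_\ell\,z'\,b_\ell.$$

The first covers every vertex of the switch except $z'$. The second covers every vertex except $z$.

Take a switch on $z_j,z_{j+1}$ for each $1\le j<N$, with the switches otherwise disjoint. Proceed as in Type I, but let the route of the first pair also traverse all switches in turn. It enters each at $a_1$ and leaves at $b_\ell$, along long paths.

To omit $z_i$, use the path containing $z_j$ in switch $j$ when $j<i$, and the path containing $z_{j+1}$ when $j\ge i$. The resulting disjoint paths cover all vertices used so far except $z_i$. By the count in Type I, the unused vertices are equally divided between $A$ and $B$. Insert them into a long path outside the switches. This one template now provides the required paths for every $Z=\{z_i\}$.

**Type III: connectivity.** Make one template in which every two ports are joined by $k$ long paths.

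Also make one template for each class $C=\{z_1,\dots,z_N\}$. Take $k$ disjoint paths starting at $k$ distinct ports and avoiding $C$. Each is a concatenation of $N$ long paths whose final vertices lie on the side opposite $C$. Join $z_j$ to the final vertex of the $j$th long path in each concatenation. Every vertex of $C$ then has $k$ paths to distinct ports, disjoint except at their common start.

### Completing the proof

*The templates fit in $V$.* Let $r=\min(|A|,|B|)$. Before the final insertion of unused vertices, a template uses at most $\gamma N+\gamma'$ vertices. Here $N\le r/L+1$ is the largest class size, the positive integer $\gamma$ depends only on $k,g$, and $\gamma'$ depends only on $k,g,M$. Take $L=2\gamma$. The bound is then $r/2+O(1)$, so both sides have enough vertices when $r$ is large.

*The templates are sparse.* After the ports are identified, a cycle using an edge of a long path contains that whole path. The edges outside long paths meet no port. They form either a chain of $(2\ell+2)$-cycles, with consecutive cycles sharing one vertex, or a collection of disjoint stars. Thus no cycle is shorter than $g$.

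*The templates can be superimposed.* Their number and their maximum degrees are bounded in terms of $k,g,M$. For large $r$, Lemma 7 therefore lets us add permuted copies of them one at a time. We obtain a sparse bipartite graph $H$ with sides $A,B$ and bounded maximum degree.

The permutations fix the ports and preserve the classes, so each template retains its stated property. Types I and II make $H$ flexible. Finally, delete fewer than $k$ vertices. By Type III, the remaining ports lie in one component, and every other remaining vertex has a path to one of them. Hence $H$ is $k$-connected. ∎
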